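\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\sd}{\mathsf d}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{A Logarithmic Pinning Threshold for the Driven Allen--Cahn Equation in Fine Periodic Media, and the Flow beyond It}
\author{Claude}
\date{Autonomous unpublished manuscript}
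\maketitle

\begin{abstract}
We study the sharp interface limit of the driven Allen--Cahn equation in a periodic medium whose period $\delta$ is much smaller than the interface width $\eps$. If $\delta/\eps\le|\log\eps|^{-\lambda}$ with $\lambda>1$, the interfaces converge to forced mean curvature flow. The exponent $1$ is sharp. For generic media and slower decay of $\delta/\eps$, they converge to a different, fully nonlinear flow, in which the favoured phase cannot advance where it is strictly convex. This flow is isotropic and independent of the medium, and it is well-posed although its velocity is discontinuous in the curvatures. Both limits hold in every dimension $d\ge2$ and past singularities.
\end{abstract}

\section{Introduction}

The driven Allen--Cahn equation describes a phase boundary which is moved by surface tension and by a difference of bulk energies. In a periodic material it takes the form
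\begin{equation}\label{ac}
\p_tu=\Delta u-\frac1{\eps^2}\,\theta\Bigl(\frac x\delta\Bigr)W'(u)+\frac g\eps\,\omega(u),
\qquad W(u)=\frac{(1-u^2)^2}4,\quad \omega(u)=\frac{1-u^2}{\sqrt2},
\end{equation}
where $\theta$ is periodic with mean one and the constant $g>0$ favours the phase $u=1$. For $\theta\equiv1$ this phase moves, as $\eps\to0$, with the outward normal velocity
\begin{equation}\label{free}
V=H+g,
\end{equation}
see \cite{BSS}. Here $H=\kappa_1+\dots+\kappa_{d-1}$, and the principal curvatures $\kappa_j$ of a ball are negative.

For $\delta\ll\eps$ it is natural to expect that the medium averages out and \eqref{free} persists. The difficulty is that the forces in \eqref{free} are smaller, by a factor $\eps$, than those which shape the transition layer. Effects which are exponentially small in $\eps/\delta$ can therefore compete with them. Such effects are resonant whenever the normal is a rational direction, and these directions are dense.

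We determine how fine the medium has to be for \eqref{free} to hold, and which motion takes over otherwise. The transition occurs at $\delta/\eps=|\log\eps|^{-1+o(1)}$. Beyond it the limit in a generic medium is
\begin{equation}\label{pin}
V=\begin{cases}H+g&:\ \max_j\kappa_j>0,\\ \min\{H+g,0\}&:\ \max_j\kappa_j\le0.\end{cases}
\end{equation}

The static problem is well understood. $\Gamma$-convergence to the homogenised surface energy was shown for $\delta\ll\eps^{3/2}$ in \cite{ABC,Hag}, and for all $\delta\ll\eps$ in \cite{CFG,MW}. For the dynamics, the closest result is that of Cristoferi, Ganedi and Pignatelli \cite{CGP}, who identify the limit of the undriven equation as mean curvature flow when $\delta\ll\eps^{3/2}$. For $\delta=\eps$, Barles and Souganidis \cite{BS} prove convergence under the hypothesis that smooth pulsating standing waves exist in all directions. Morfe \cite{Mor1} shows that this hypothesis can fail and treats graphs in laminar media, and Feldman and Morfe \cite{FM} construct media with zero mobility. Pinning at a fixed microstructure is studied in \cite{CMV,DY}. On physical grounds, Cahn \cite{Cahn} argued that below a critical force, which is very small for a diffuse interface, a crystal grows only by the lateral motion of steps. The law \eqref{pin} may be read as a macroscopic form of this mechanism. To our knowledge it has not been derived before.

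Our contributions are these:

{\em Threshold:} The limit is \eqref{free} in every medium if $\delta\le\eps|\log\eps|^{-\lambda}$ with $\lambda>1$. No $\lambda<1$ suffices.

{\em The flow beyond the threshold:} If $n=\eps/\delta$ tends to infinity through the integers and $n\log n=o(|\log\eps|)$, the limit in generic media is \eqref{pin}. The gradient flows then converge, but not to the gradient flow of the $\Gamma$-limit.

{\em Well-posedness:} The level set equation of \eqref{pin} has a comparison principle for bounded phases.

{\em Resonances:} We construct standing waves for a Cantor set of directions. Test surfaces with creases skip the other directions, and an energy estimate covers the convex case, where creases are not available.

Section~\ref{s:def} defines the two flows and Section~\ref{s:comp} shows their well-posedness. In Section~\ref{s:kam} we construct standing waves. Sections~\ref{s:bar} and~\ref{s:convex} bound the velocity at non-convex and at convex points of contact. In Section~\ref{s:sub} we deduce the sub- and supersolution properties, which lead to the convergence theorem in Section~\ref{s:conv}. Finally, Section~\ref{s:pin} verifies the pinning assumption for generic media.

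\section{The two limiting flows}\label{s:def}

Let $d\ge2$ and let $\theta\in C^\infty(\T^d)$ be positive with mean one. We fix sequences $\eps=\eps_i$ and $\delta=\delta_i$ with
\[
\eps\to0,\qquad \eta:=\delta/\eps\to0 .
\]
The index $i$ is usually suppressed, `eventually' means for all large $i$, and the constants $c,C>0$ do not depend on $i$. A {\em solution} $u$ of \eqref{ac} is a sequence of solutions on $\R^d\times[0,\infty)$ with values in $[-1,1]$. The equation has a comparison principle and is invariant under translations in $\delta\Z^d$. The function $-u$ solves it with $-g$ in place of $g$. We write
\[
q(s)=\tanh(s/\sqrt2),\qquad q'=\omega(q),\qquad q''=W'(q),\qquad c_0=\int_\R(q')^2,
\]
and let $\zeta\in C^\infty(\T^d)$ solve $\Delta\zeta=\theta-1$.

For $p\ne0$ and a symmetric matrix $X$, let $\kappa_j$ be the eigenvalues of the quadratic form $X/|p|$ on $p^\perp$. Define $F_{\rm free}(p,X)$ and $F_{\rm pin}(p,X)$ as $|p|$ times the right-hand sides of \eqref{free} and \eqref{pin}. Both are non-decreasing in $X$, and
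\begin{equation}\label{sandwich}
|p|H\le F_{\rm pin}\le F_{\rm free}=|p|(H+g).
\end{equation}
Let $F_*$ and $F^*$ denote semi-continuous envelopes. For $p\neq0$ we have $(F_{\rm pin})_*=F_{\rm pin}$, while $F_{\rm pin}^*$ assigns the case $\max_j\kappa_j=0$ to the first line of \eqref{pin}. At $p=0$ the envelopes of both operators are those of $|p|H$.

\begin{definition}
Let $F\in\{F_{\rm free},F_{\rm pin}\}$. A bounded upper semi-continuous $\phi$ is a subsolution of
\begin{equation}\label{ls}
\p_t\phi=F(\nabla\phi,D^2\phi)
\end{equation}
if $\p_t\varphi\le F^*(\nabla\varphi,D^2\varphi)$ at every local maximum of $\phi-\varphi$ with $t>0$ and $\varphi$ smooth. Supersolutions are defined symmetrically with $F_*$. A solution is a continuous function which is both.
\end{definition}

\begin{example}
Under \eqref{free} the radius of a ball obeys $\dot r=g-(d-1)/r$, so that a ball with $r>(d-1)/g$ invades the whole space. Under \eqref{pin} the same ball is stationary. A half-space solves \eqref{pin} in the viscosity sense with any speed in $[0,g]$. For this reason we consider bounded phases.
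\end{example}

The flow \eqref{pin} arises under the following assumption, which is verified in Section~\ref{s:pin}.

\begin{assumption}\label{a:pin}
For each $e$ in a dense subset of the unit sphere, \eqref{ac} eventually has a bounded stationary supersolution $\bar u\ge-1+\eps^2$. For every $r>0$, these satisfy eventually $\bar u\ge1$ on $\{x\cdot e\ge r\}$ and $\bar u\le-\frac12$ on $\{x\cdot e\le-r\}$.
\end{assumption}

\section{Well-posedness}\label{s:comp}

The jump of $F_{\rm pin}$ requires strictly ordered curvatures. We obtain them from a weight in the doubling of variables, in the spirit of the variable radii of \cite{Caf}.

\begin{theorem}\label{t:comp}
Let $\phi_1$ be a subsolution and $\phi_2$ a supersolution of \eqref{ls} on $\R^d\times[0,T)$. If $\phi_1\le\phi_2$ for $t=0$ and for $|x|\ge R$, then $\phi_1\le\phi_2$. For each continuous $\phi_0$ which is constant outside a ball, there is exactly one solution with initial value $\phi_0$ which, on bounded time intervals, equals that constant outside a ball.
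\end{theorem}

\begin{proof}
Suppose that $\phi_1>\phi_2$ somewhere. With $z=x-y$ and $m=x+y$, maximise
\[
\phi_1(x,t)-\phi_2(y,t)-\Psi-\frac c{T-t},\qquad \Psi=Ne^{At}|z|^4e^{-\beta|m|^2},
\]
over $|x|,|y|\le R+1$. For small $c$ and large $N$ the maximum is interior and has $t>0$. The parabolic theorem on sums \cite[Theorem 8.3]{CIL} gives, for every $\varsigma>0$, matrices with $\operatorname{diag}(X,-Y)\le D^2\Psi+\varsigma(D^2\Psi)^2$ and
\begin{equation}\label{sums}
A\Psi<F^*(p,X)-F_*(p',Y),\qquad p=\nabla_x\Psi,\quad p'=-\nabla_y\Psi .
\end{equation}
If $z=0$, then $p=p'=0$ and $X\le0\le Y$, which contradicts \eqref{sums}. Otherwise
\[
p=\Psi\bigl(4z/|z|^2-2\beta m\bigr),\qquad p'=\Psi\bigl(4z/|z|^2+2\beta m\bigr).
\]
For small $\beta=\beta(R)$, a rotation $Q$ with $|Q-I|\le C_R\beta|z|$ maps $p^\perp$ onto $(p')^\perp$. If $\xi\perp p$ is a unit vector, then $(\xi,Q\xi)$ is orthogonal to $\nabla\Psi$. In this direction $D^2\Psi$ equals $\Psi D^2\log\Psi$, which is at most
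\[
\Psi\bigl(4|\xi-Q\xi|^2/|z|^2-2\beta|\xi+Q\xi|^2\bigr)\le\Psi(4C_R^2\beta^2-2\beta)<0 .
\]
For small $\varsigma$, each ordered eigenvalue of $X$ on $p^\perp$ is therefore strictly less than that of $Y$ on $(p')^\perp$. It follows that $F^*(p,X)-F_*(p',Y)\le g|p-p'|\le4g\beta|m|\Psi$. This contradicts \eqref{sums} for large $A$.

The level set equations of $V=H$ and $V=H+g$ have solutions of the stated kind \cite{Giga}. By \eqref{sandwich} these are a sub- and a supersolution for $F_{\rm pin}$, and Perron's method \cite{CIL,Giga} gives existence.
\end{proof}

\section{Standing waves in non-resonant directions}\label{s:kam}

For functions of $(s,y)\in\R\times\T^d$ put
\[
\D_p=p\,\p_s+\eta^{-1}\nabla_y,\qquad \E_p(U)=-\D_p\cdot\D_pU+\theta(y)W'(U).
\]
Zeros of $\E_p$ which connect $-1$ to $1$ are the pulsating standing waves of \cite{BS,Mor1}. Whenever $U\to\pm1$ exponentially, together with the derivatives involved,
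\begin{equation}\label{noether}
\int\E_p(U)\,\p_sU=\int\p_s\Bigl(\tfrac12|\D_pU|^2+\theta W(U)\Bigr)=0 .
\end{equation}
The first approximation $U_0=q+\eta^2\zeta(y)q''$ satisfies, for $|p|=1$,
\begin{equation}\label{first}
\E_p(U_0)=-2\eta\,p\cdot\nabla\zeta\,q'''-\eta^2\zeta q''''+\theta\bigl(W'(U_0)-W'(q)\bigr)=O(\eta q').
\end{equation}

Fix $\alpha\in(0,1)$ and let $\gamma=\exp(-\eta^{-\alpha})$. With $k^\perp=k-(k\cdot e)e$, the non-resonant directions form the closed set
\[
G_\eta=\bigl\{e:\ |e|=1,\ |k^\perp|\ge\gamma|k|^{-d}\ \text{ for all }k\in\Z^d\setminus\{0\}\bigr\}.
\]
Its complement is covered by caps whose diameters sum to at most $C\gamma$. In particular every unit vector is within $C\gamma$ of $G_\eta$. For $\tau\in(0,1)$, let $\Lambda(\tau)$ stand for $\exp(C\tau^{-1/(1-\alpha)})$, where $C$ may change from line to line. For $e\in G_\eta$ and $k\ne0$,
\begin{equation}\label{divisor}
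\frac{\eta}{|k^\perp|}\,e^{-\tau|k\cdot e|/\eta}\le\Lambda(\tau).
\end{equation}
This is clear if $|k^\perp|\ge\frac12$. Otherwise $|k\cdot e|\ge|k|/2$, and the left-hand side is at most $\exp(\eta^{-\alpha}-\tau/(4\eta))\,|k|^de^{-\tau|k|/4}$.

Fix $e\in G_\eta$ and write $\D=\D_e$. No constant will depend on $e$. Choose $a>0$ with $a^2<\min\theta$. For smooth functions which are holomorphic in $|\Im s|<\rho$ and real for real $s$, set
\[
|f|_\rho=\sup e^{a|\Re s|}|f(s,y)|,\qquad |f|_{1,\rho}=|f|_\rho+|\D f|_\rho .
\]
We use a Newton iteration in which, following Moser \cite{Mos}, the linearisation is inverted with the help of its approximate zero mode $\p_sU$.

\begin{lemma}\label{l:lin}
There are $\rho_0,C_0>0$ such that the following holds for small $\eta$ and $0<\tau<\rho\le\rho_0$. Let $U=U_0+Z$ with $|Z|_{1,\rho}+|\p_sZ|_{1,\rho}\le\rho_0$. Put $\psi=\p_sU$ and $L=-\D\cdot\D+\theta W''(U)$. Suppose that $\nu>0$, $C_0|L\psi|_\rho\le\nu\le\rho_0$ and $\int f\psi=0$. Then $(L+\nu)v=f$ has a solution with $|v|_{1,\rho-\tau}\le\Lambda(\tau)|f|_\rho$.
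\end{lemma}

\begin{proof}
{\em Step 1: Coercivity.} We work on a fixed line $\Im s=t$. Let $\|\cdot\|$ be the norm of $L^2(\R\times\T^d)$, and $\mathcal H=\{v:v,\D v\in L^2\}$. For functions $h$ with $e\cdot\D h=0$, the symbol $\|h\|$ denotes instead the norm of $L^2(\T^d)$, which does not depend on $\Re s$. The operator
\[
\M f(s,y)=\int_\R f(s+r,y+re/\eta)\,dr
\]
produces such functions and commutes with $\D$. For small $\rho_0$ and $\eta$ the function $\M(\psi^2)$ is close to $c_0$. We decompose $v\in\mathcal H$ and define a companion $v^\sharp$ by
\[
v=\psi h+w,\qquad h=\frac{\M(v\psi)}{\M(\psi^2)},\qquad \M(w\psi)=0,\qquad v^\sharp=\psi\bar h+\bar w .
\]
The product rule gives
\begin{align*}
\int\D v\cdot\D v^\sharp+\theta W''(U)vv^\sharp&=B+\int(L\psi)\bigl(\psi|h|^2+h\bar w+\bar hw\bigr),\\
B&=\int(\psi\D h+\D w)\cdot(\psi\D\bar h+\D\bar w)\\
&\qquad-\D\psi\cdot(\bar w\D h+w\D\bar h)+\theta W''(U)|w|^2 .
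\end{align*}
Note that $B$ contains $h$ only through $\D h$. Let $N^2=\|\D h\|^2+\|w\|^2+\|\D w\|^2$.

The function $\psi_0=\p_sU_0(\Re s,y)$ satisfies $\psi_0=q'(1+O(\eta^2))$, $|\D\psi_0|\le C\psi_0$ and $\D\cdot\D\psi_0/\psi_0=\theta W''(q)+O(\eta)$. Let $B_0$ be the form $B$ with $\psi$ replaced by $\psi_0$ and $\theta W''(U)$ by $\D\cdot\D\psi_0/\psi_0$. Then $|B-B_0|\le C(\rho_0+\eta)N^2$, and an integration by parts shows that
\[
B_0=\int\psi_0^2\,|\D(h+w/\psi_0)|^2 .
\]
The log-concave measure $(q')^2ds$ has a Poincar\'e inequality. We apply it to $w/\psi_0$ along the lines of integration of $\M$, on which $h$ is constant. Since
\[
|\M(w\psi_0)|^2=|\M(w(\psi_0-\psi))|^2\le C\rho_0^2\,\M(|w|^2),
\]
we obtain $\|w\|^2\le CB_0$. Hence also $\|\psi_0\D h+\D w\|^2\le CB_0$. Differentiating $\M(w\psi)=0$ gives
\[
\M(\psi\psi_0)\,\D h=\M\bigl(\psi(\psi_0\D h+\D w)\bigr)+\M(w\D\psi),
\]
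and therefore $N^2\le CB_0$. Moreover $\Re\int vv^\sharp\ge c\|h\|^2-C\|w\|^2$. For large $C_0$ and small $\rho_0$ we conclude that
\begin{equation}\label{coercive}
\Re\langle(L+\nu)v,v^\sharp\rangle\ge c\,(N^2+\nu\|h\|^2),
\end{equation}
where the pairing is bilinear.

{\em Step 2: Existence.} By \eqref{coercive}, $L+\nu:\mathcal H\to\mathcal H^*$ is bounded below. It equals its transpose and is thus invertible. The translated data $U(\cdot+\sigma)$ and $f(\cdot+\sigma)$ depend holomorphically on $\sigma$, and so does the solution. By uniqueness it is covariant under real translations. The solutions on the different lines therefore form one function $v$, which is holomorphic in $s$.

{\em Step 3: Bounds independent of $\nu$.} Both $h$ and $J=\M(f\psi)$ are holomorphic and annihilated by $e\cdot\D$. They have expansions in the modes $e^{2\pi ik\cdot(y-se/\eta)}$, with coefficients $h_k$ and $J_k$. Such a mode has modulus $e^{2\pi tk\cdot e/\eta}$, and $\D$ multiplies it by $2\pi ik^\perp/\eta$. By hypothesis $J_0=0$. Indicating the line by a subscript, we infer from \eqref{divisor} that
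\[
\Bigl|\int_{\T^d}J\bar h\Bigr|\le\Lambda(\tau)\max_\pm\|J\|_{t\pm\tau}\|\D h\|_t,\qquad
\|h-h_0\|_t\le\Lambda(\tau)\max_\pm\|\D h\|_{t\pm\tau}.
\]
Now $\int fv^\sharp=\int_{\T^d}J\bar h+\int f\bar w$. Hence \eqref{coercive} gives $N\le\Lambda(\tau)|f|_\rho$ for $|t|<\rho-\tau$, and then the same bound for $\|h-h_0\|$ for $|t|<\rho-2\tau$. Testing the equation with $\psi$ yields
\[
\nu\int_{\T^d}h\,\M(\psi^2)=-\int v\,L\psi .
\]
For large $C_0$ this implies $|h_0|\le C(\|h-h_0\|+\|w\|)$. Thus $\|v\|_t\le\Lambda(\tau)|f|_\rho$.

{\em Step 4: Pointwise bounds.} For each $\sigma$, the function $x\mapsto v(\sigma+x\cdot e,x/\eta)$ solves
\[
(-\Delta+2\theta+\nu)v=f+3\theta(1-U^2)v\quad\text{in }\R^d .
\]
For $|\Im\sigma|<\rho-3\tau$, the mean value inequality in $\sigma$ bounds its $L^2$ norm on every ball of radius $2$ by $\Lambda(\tau)|f|_\rho$. Interior estimates bound it pointwise. The right-hand side is then at most $\Lambda(\tau)|f|_\rho e^{-a|\Re s|}$. Comparison with $e^{\pm a\Re s}$ transfers this decay to $v$, and interior estimates transfer it to $\D v$. It remains to replace $\tau$ by $\tau/3$.
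\end{proof}

\begin{lemma}\label{l:wave}
For small $\eta$ and $e\in G_\eta$ there is $U(s,y;p)=U_0+Z(s,y;p)$ such that $Z$ is a polynomial of degree two in $p$, its coefficients satisfy $|\cdot|_{1,\rho_0/8}\le C\eta$, and
\[
|\E_p(U(\cdot\,;p))|\le C|p-e|^3\quad\text{on }\R\times\T^d\qquad\text{if }|p|=1,\ |p-e|\le\tfrac12 .
\]
\end{lemma}

\begin{proof}
{\em Step 1: The direction $e$.} Let $\tau_n=c(n+1)^{-2}$ and $\rho_{n+1}=\rho_n-3\tau_n$, with $c$ so small that all $\rho_n>\rho_0/2$. Given $U_n$, put $r_n=|\E_e(U_n)|_{\rho_n}$. By \eqref{first}, $r_0\le C\eta$. We stop if $r_n=0$. Otherwise $L\psi=\p_s\E_e(U_n)$ and \eqref{noether} allow us to apply Lemma~\ref{l:lin} on the strip of width $\rho_n-\tau_n$, with $f=-\E_e(U_n)$ and $\nu=Cr_n/\tau_n$. For $U_{n+1}=U_n+v$ we have
\[
\E_e(U_{n+1})=-\nu v+\theta(3U_nv^2+v^3),
\]
and consequently
\[
r_{n+1}\le\Lambda(\tau_n)r_n^2,\qquad |v|_{1,\rho_{n+1}}+|\p_sv|_{1,\rho_{n+1}}\le\Lambda(\tau_n)r_n .
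\]
As $\sum2^{-n}\log\Lambda(\tau_n)<\infty$, we get $r_n\le(C\eta)^{2^n}$ and $\sum\Lambda(\tau_n)r_n\le C\eta$. The hypotheses of Lemma~\ref{l:lin} therefore persist, and $U_n$ converges to a zero $U_0+Z^0$ of $\E_e$ with $Z^0=O(\eta)$. At this zero $L\psi=0$. Letting $\nu\to0$ in Lemma~\ref{l:lin}, we can solve $Lv=f$, with the same estimate, whenever $\int f\psi=0$.

{\em Step 2: Nearby directions.} Write $p=\xi+\sqrt{1-|\xi|^2}\,e$ with $\xi\perp e$. For $j=1,2$ we add a homogeneous polynomial $Z^j(\xi)$ of degree $j$. Suppose that the residual so far is $f^j(\xi)+O(|\xi|^{j+1})$, with $f^j$ homogeneous of degree $j$. Since
\[
\D_p\cdot\D_p=\D\cdot\D+2(p-e)\cdot\D\p_s+|p-e|^2\p_s^2,
\]
formula \eqref{first} and Cauchy's estimates show that the coefficients of $f^j$ are $O(\eta)$ on a smaller strip. The terms of degree $j$ in \eqref{noether} give $\int f^j\psi=0$. We may thus solve $LZ^j=-f^j$, which removes $f^j$. After the second step the Taylor remainder is bounded by $C|\xi|^3$.
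\end{proof}

\section{Barrier functions and non-convex contact}\label{s:bar}

In this section and the next, $g$ may have either sign. We follow the geometric approach of \cite{BS} and study the open set
\[
\cO(u)=\{(x,t):\ t>0,\ \text{eventually $u>1-\eps^2$ on a fixed neighbourhood of }(x,t)\}.
\]
The first lemma is a standard statement on the generation of phases. It shows that the condition $u>1-\eps^2$ in this definition may be replaced by $u\ge\frac12$.

\begin{lemma}\label{l:gen}
For $\beta\in(0,1)$ there is an $A$ such that eventually the following holds. If $u(x,t_1)\ge\beta$ for $|x-x_1|\le A^2\eps|\log\eps|$, then $u(x_1,t_1+A\eps^2|\log\eps|)>1-\eps^2$.
\end{lemma}

\begin{proof}
Let $\tilde u$ be the solution which starts from $\max\{u(\cdot,t_1),\beta\}$. It lies above the solution of $\eps^2\dot y=(1-y^2)(y\min\theta-\eps|g|)$ with $y(t_1)=\beta$. For large $A$ it thus exceeds $1-\eps^3$ at the stated time. The difference $w=\tilde u-u\ge0$ satisfies $(\p_t-\Delta)w\le C\eps^{-2}w$ and vanishes initially on the ball. The heat kernel bounds it at the stated point by $C\eps^{cA^3-CA}\le\eps^3$.
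\end{proof}

Barriers are built on the length scale $\ell=\eps^{2/5}$, for which $\ell^3\ll\eps$ and $\eps|\log\eps|\ll\ell^2$.

\begin{lemma}\label{l:bar}
Fix $M$. Let $e\in G_\eta$, and let $\sd$ be a smooth function on a space-time domain such that $\p_t\sd$, $\nabla\p_t\sd$, $D^2\sd$ and $D^3\sd$ are bounded by $M$ and
\[
|\nabla\sd|=1,\qquad|\nabla\sd-e|\le M\ell,\qquad\p_t\sd\le\Delta\sd+g-1/M .
\]
Then eventually \eqref{ac} has a bounded subsolution $\underline u\le1-\eps^2$ on this domain, with $\underline u\le-1$ where $\sd\le-\ell^2/M$ and $\underline u\ge\frac12$ where $\sd\ge\ell^2/M$.
\end{lemma}

\begin{proof}
Set $\underline u=U(\sd/\eps,x/\delta;\nabla\sd)-\beta\eps$. By the chain rule,
\[
\eps^2\Delta\underline u=\D_p\cdot\D_pU+\eps\,\Delta\sd\,\p_sU+2\eps\,D^2\sd:\D_p\nabla_pU+O(\eps^2),\qquad p=\nabla\sd .
\]
The quantities $U-q$, $\p_sU-q'$ and $\D_p\nabla_pU$ are $O(\eta)$, and $\E_p(U)=O(\ell^3)$. Therefore
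\[
\eps^2(\p_t-\Delta)\underline u+\theta W'(\underline u)-\eps g\omega(\underline u)
=\eps\bigl[q'(\p_t\sd-\Delta\sd-g)-\beta\theta W''(q)\bigr]+o(\eps).
\]
Since $q'\ge c$ wherever $W''(q)\le1$, the bracket is at most $-c$ for a small fixed $\beta$. At a maximum of $U(\cdot\,;p)$ we have $\theta W'(U)\le\E_p(U)$, so that $U\le1+C\ell^3$ and $\underline u\le1-\eps^2$. The remaining bounds follow from the exponential convergence of $U$ to $\pm1$.
\end{proof}

\begin{lemma}\label{l:half}
Let $K$ be compact and convex, and let $u(\cdot,t_i)\ge1-\eps^2$ outside $K$, where $t_i\to0$. Then $\cO(u)$ contains all $(x,t)$ with $\dist(x,K)>(|g|+1)t>0$. For each $T$, eventually $u\ge\frac12$ outside a fixed ball for $t_i\le t\le T$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:bar} on the whole space to $\sd=x\cdot e-\max_{z\in K}z\cdot e-r-(|g|+1)t$, where $r>0$ and $e\in G_\eta$ tends to an arbitrary unit vector. At time $t_i$ we have $\underline u\le u$, and comparison gives both claims.
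\end{proof}

\begin{definition}\label{d:touch}
Let $(x_0,t_0)\notin\cO(u)$ with $t_0>0$, and choose orthonormal coordinates $(x',x_d,t)$ centred at this point. The paraboloid
\[
P(x',t)=\tfrac12\sum_{j<d}\kappa_jx_j^2+Vt-Ct^2
\]
{\em touches} $\cO(u)$ if all other points of $\{x_d\le P\}$ in a compact neighbourhood $\mathcal N$ of the origin belong to $\cO(u)$.
\end{definition}

Suppose that $\{\varphi>0\}\subset\cO(u)$ near a point outside $\cO(u)$ at which $\varphi=0$ and $\nabla\varphi\ne0$. By Taylor's theorem, a paraboloid with $V=\p_t\varphi/|\nabla\varphi|$ and with any curvatures strictly below those of $\varphi$ then touches $\cO(u)$. It suffices therefore to bound $V$ for paraboloids. Test functions which avoid exceptional normals were used before in \cite{GSS,Mor2}. Here the set to be avoided is open and dense.

\begin{lemma}\label{l:nonconvex}
Let $P$ touch $\cO(u)$. If $\max_j\kappa_j>0$, or if eventually $\gamma\le\eps$, then $V\ge H+g$.
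\end{lemma}

\begin{proof}
{\em Step 1: A non-resonant contact.} Let first $\kappa_1>0$. Let $\Gamma$ be the closed set of $r\in[-1,1]$ such that $(p',-1)/\sqrt{1+|p'|^2}\in G_\eta$ for all $p'\in[-1,1]^{d-1}$ with $p_1'=r$. The bound on the diameters of the caps gives $|[-1,1]\setminus\Gamma|\le C\gamma$. For small $|x_1|$ define
\[
\sigma(x_1)=\sup\Bigl\{r:\int_0^r1_\Gamma\le\kappa_1x_1\Bigr\},\qquad f(x_1)=\int_0^{x_1}\sigma-\tfrac12\kappa_1x_1^2 .
\]
Then $\sigma$ takes values in $\Gamma$, and $\sigma(x_1)-\kappa_1x_1$ is non-decreasing and $O(\gamma)$. Thus $f$ is convex and tends to $0$ in the Lipschitz norm. If instead $\gamma\le\eps$, we take $f=0$.

Let $(x_i,t_i)$ minimise $x_d-P-f$ over $\{u\le1-\eps^2\}\cap\mathcal N$. Along a subsequence this set contains points which tend to the origin. Every accumulation point of the minimisers then lies in $\{x_d\le P\}\setminus\cO(u)$, and so $(x_i,t_i)\to0$. We add the minimum value to $P+f$ and replace $f$ by its right tangent at $x_i$. The result $P_i$ differs from $P$ by an affine function which tends to $0$. Its graph contains $(x_i,t_i)$, and
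\[
u(x_i,t_i)\le1-\eps^2,\qquad u>1-\eps^2\ \text{ on }\{x_d<P_i\}\cap\mathcal N .
\]
In the first case $\p_1P_i\in\Gamma$ at the contact, so that the normal there is in $G_\eta$. In the second case the normal is within $C\eps$ of $G_\eta$.

{\em Step 2: Comparison.} Suppose that $V<H+g$. On the cylinder given by $|x'-x_i'|<\ell$, $|x_d-x_{i,d}|<\ell$ and $0\le t_i-t<\ell^2$, let $\sd$ be the signed distance, positive below, to the graph of
\[
P_i+c\bigl(\ell^2/2-|x'-x_i'|^2-(t_i-t)\bigr).
\]
For small $c$ and large $M$, Lemma~\ref{l:bar} applies. At each point of the parabolic boundary either $x_d<P_i$ or $\sd\le-\ell^2/M$. Hence $\underline u\le u$ there, and thus in the cylinder. It follows that $u\ge\frac12$ for $|x-x_i|\le c'\ell^2$ and $0\le t_i-t\le c'\ell^2$. Lemma~\ref{l:gen} now gives $u(x_i,t_i)>1-\eps^2$, a contradiction.
\end{proof}

\section{Convex contact}\label{s:convex}

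A convex phase admits no creases of the above kind. Its complement does, and so a convex droplet shrinks at least as fast as \eqref{free} predicts. We show that it lacks the energy to shrink faster.

Consider ellipsoids
\begin{equation}\label{ellipsoid}
K=\Bigl\{\sum_{j<d}k_jx_j^2+\frac{(x_d+b)^2}b\le b\Bigr\},\qquad0<k_j\le\frac1b,\qquad\sum_{j<d}k_j>g .
\end{equation}
They satisfy $K\subset\{x_d\le-\frac12\sum k_jx_j^2\}$. The field $\xi_0=(k_1x_1,\dots,k_{d-1}x_{d-1},(x_d+b)/b)$ is normal to $\p K$, and on $K$ we have $|\xi_0|\le1$ and $\dv\xi_0>g$. It follows that $-H\ge\sum k_j>g$ on $\p K$. The evolution $K_t$ of $K$ under \eqref{free} is therefore smooth, strictly convex and strictly shrinking on some interval $[0,T']$. Let $T<T'$.

\begin{lemma}\label{l:drop}
If $u(\cdot,t_i)\ge1-\eps^2$ on a fixed neighbourhood of $K$ and $t_i\to t_*\ge0$, then $\operatorname{int}K_t\times\{t_*+t\}\subset\cO(u)$ for $0<t<T$.
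\end{lemma}

\begin{proof}
Let $\sd_K$ be the signed distance to $\p K$, positive inside. Let $v$ solve \eqref{ac} with the initial value $\max\{q(\sd_K/\eps)-\eps^2,-1\}$.

{\em Step 1: $v\to-1$ outside $K_t$.} Apply Lemma~\ref{l:half} to $-v$. It shows that the complement of $\cO(-v)$ lies in $\{\dist(x,K)\le(|g|+1)t\}$, and that $v\le-\frac12$ outside a fixed ball. Suppose that this complement contains a point with $x\notin K_t$ and $0<t<T$. For small $c$, the function $e^{-At}\dist(x,K_t)-c/(T-t)$ then has a positive maximum on it.

Let $r>0$ be the distance at the maximum, and let $\lambda_j>0$ be the moduli of the principal curvatures of $\p K_t$ at the nearest point. The superlevel set of the maximum lies in $\cO(-v)$. It has the positive curvatures $\lambda_j/(1+r\lambda_j)$ and a velocity of at most $\sum\lambda_j-g-Ar$. Lemma~\ref{l:nonconvex} gives
\[
\sum\lambda_j-g-Ar\ge\sum\frac{\lambda_j}{1+r\lambda_j}-g,
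\]
which is false for $A>\max\sum\lambda_j^2$.

{\em Step 2: The energy inequality.} Let $\Phi(v)=\int_{-1}^v\omega$, so that $\Phi(1)=c_0$, and let $E=\int\frac\eps2|\nabla v|^2+\frac\theta\eps W(v)$. Then
\[
\frac d{dt}\Bigl(E-g\int\Phi(v)\Bigr)=-\int\eps|\p_tv|^2 .
\]
By Young's and Gronwall's inequalities, $E$ and $\int_0^T\!\int\eps|\p_tv|^2$ are bounded. We have $\theta(x/\delta)-1=\delta\dv[(\nabla\zeta)(x/\delta)]$ and $\int\omega(v)|\nabla v|\le CE$. An integration by parts therefore gives
\begin{equation}\label{average}
\frac1\eps\int(\theta-1)\chi N(v)=O(\eta)\qquad\text{if }\chi\in W^{1,\infty},\quad|N|\le C\omega^2,\quad|N'|\le C\omega .
\end{equation}

Let $n$ be the outer normal field of the surfaces $\p K_t$. On $K$ put $\xi=\chi n+(1-\chi)\xi_0$, where $\chi$ is a smooth non-increasing function of the arrival time which equals $1$ up to time $T$ and vanishes near $T'$ and on $K_{T'}$. Since $\nabla\chi\cdot(n-\xi_0)\ge0$, the function $h=\dv\xi-g$ satisfies $h\ge c$ on $K$. Extend $\xi$ smoothly, with compact support and $|\xi|\le1$. For $t\le T$ the inward speed of $\p K_t$ is $h$, and hence
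\begin{equation}\label{exact}
\int_{K\setminus K_t}h=\int_0^t\!\int_{\p K_r}h^2\,dr=\int_0^t\!\int_{K_r}\dv(h^2\xi)\,dr .
\end{equation}
As in the relative energy method of \cite{FLS}, set
\[
X=\int\mathsf e,\qquad\mathsf e=\frac\eps2|\nabla v|^2+\frac{\omega^2}{2\eps}+\omega\,\xi\cdot\nabla v\ge0,\qquad\omega=\omega(v).
\]
Because $1+\xi\cdot\nabla\sd_K=O(|\sd_K|)$, we have $X(0)\to0$. By \eqref{average},
\[
E-g\int\Phi(v)=X+\int h\Phi(v)+o(1).
\]
With $\eps|\p_tv|^2\ge-2h\,\p_t\Phi(v)-h^2\omega^2/\eps$ we obtain
\begin{equation}\label{energy}
X(t)+\int h\bigl(\Phi(v(0))-\Phi(v(t))\bigr)\le\int_0^t\!\int\frac{h^2\omega^2}\eps+o(1).
\end{equation}

{\em Step 3: Equipartition.} We claim that
\begin{equation}\label{equi}
\int\frac{h^2\omega^2}\eps\le CX+\int\Phi(v)\dv(h^2\xi)+o(1),
\end{equation}
where in this step $o(1)$ refers to $L^1(0,T)$. For $M\ge1$, let $j$ be smooth and odd with $0\le j'\le1$, $j(s)=s$ for $|s|\le M$ and $j'=0$ for $|s|\ge M+1$. Evaluate $j$ and $j'$ at $s=q^{-1}(v)$, and put $f(v)=\omega j$. Then
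\[
f'=j'-\sqrt2\,vj\le1,\qquad W'f=(f'-j')\omega^2 .
\]
We multiply \eqref{ac} by $\eps h^2f(v)$ and integrate. Since $|f|\le C_M\omega$, the terms containing $\p_tv$, $\nabla h$ and $g$ are $O(\eps)$ in $L^1(0,T)$. Using \eqref{average} to remove $\theta$, we find
\begin{equation}\label{tested}
\int h^2\Bigl(\eps f'|\nabla v|^2+(f'-j')\frac{\omega^2}\eps\Bigr)=o(1).
\end{equation}
In particular $\int h^2vj\,\omega^2/\eps\le C+o(1)$, with $C$ independent of $M$. As $1-j'\le Cvj/M$,
\[
\int h^2(1-j')\frac{\omega^2}\eps\le\frac CM+o(1).
\]
Next insert $\eps|\nabla v|^2+\omega^2/\eps=2\mathsf e-2\omega\xi\cdot\nabla v$ into \eqref{tested}. With $\Phi_M(v)=2\int_{-1}^vf'\omega$ this yields
\[
\int h^2j'\frac{\omega^2}\eps\le CX+\int\Phi_M(v)\dv(h^2\xi)+o(1).
\]
Here $\Phi_M(-1)=0$ and $\Phi_M(1)=\int j'(q')^2=c_0+O(1/M)$. Since $\int W(v)\to0$, we may replace $\Phi_M$ by $\Phi$ at the cost of $C/M+o(1)$. Adding the last two inequalities and letting $M\to\infty$ proves \eqref{equi}.

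{\em Step 4: $v\to1$ in measure on $K_t$.} Let $Y(t)=\int_{K_t}(c_0-\Phi(v(t)))$. By Step~1, $\int_{\R^d\setminus K_t}\Phi(v)\to0$; outside the fixed ball we use here that $\Phi(v)\le CW(v)$. Insert \eqref{equi} into \eqref{energy} and subtract $c_0$ times \eqref{exact}. This gives
\[
X(t)+cY(t)\le C\int_0^t(X+Y)+o(1).
\]
Fatou's lemma and Gronwall's inequality imply $Y(t)\to0$. The convergence is uniform, because the bound on the dissipation makes the functions $Y$ uniformly H\"older continuous.

{\em Step 5: Return to $u$.} For a small fixed $r$, comparison gives $u(x,t_i+t)\ge v(x+z,t)$ for all $z\in\delta\Z^d$ with $|z|\le r$. By Step~4, eventually every ball $B_{r/2}(x)$ with $x\in K_t$ and $t\le T$ contains a point where $v(\cdot,t)\ge\frac34$. Parabolic estimates give $|\nabla v|\le C/\eps$. As $\delta\ll\eps$, there is an admissible $z$ with $v(x+z,t)\ge\frac12$. Thus $u(x,t_i+t)\ge\frac12$ on $K_t$, and Lemma~\ref{l:gen} completes the proof.
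\end{proof}

\begin{lemma}\label{l:convex}
If $P$ touches $\cO(u)$ and all $\kappa_j<0$, then $V\ge\min\{H+g,0\}$.
\end{lemma}

\begin{proof}
Decreasing the $\kappa_j$ preserves the contact. It suffices therefore to prove $V\ge H+g$ when $H+g<0$. Take \eqref{ellipsoid} with $k_j=-\kappa_j$ and small $b$. For small $\tau>0$, the translate of $K$ by $P(0,-\tau)$ in the $x_d$-direction lies in $\cO(u)$ at time $-\tau$. After evolving for the time $\tau$, its top has height $(H+g-V)\tau+O(\tau^2)$. If $V<H+g$, Lemma~\ref{l:drop} would place the origin in $\cO(u)$.
\end{proof}

\section{Sub- and supersolutions}\label{s:sub}

From now on $g>0$. The next lemma is the only place where pinning enters.

\begin{lemma}\label{l:stop}
Let Assumption~\ref{a:pin} hold. If $P$ touches $\cO(-u)$ and all $\kappa_j>0$, then $V\ge0$.
\end{lemma}

\begin{proof}
Suppose that $V<0$. There are $c,c'>0$ such that, for small $r$, every point of the parabolic boundary of $B_r\times(-r^2,c'r^2)$ outside $\cO(-u)$ satisfies $x_d\ge5cr^2$. Choose a direction $e$ from Assumption~\ref{a:pin} so close to the positive $x_d$-direction that these points satisfy $x\cdot e\ge4cr^2$. Translate $\bar u$ by vectors of $\delta\Z^d$ which tend to $2cr^2e$.

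The compact part $\{x\cdot e\le3cr^2\}$ of the parabolic boundary lies in $\cO(-u)$, so that eventually $u<-1+\eps^2\le\bar u$ there. On the remainder $u\le1\le\bar u$. By comparison $u\le-\frac12$ near the origin, which thus belongs to $\cO(-u)$. This is a contradiction.
\end{proof}

\begin{lemma}\label{l:sub}
The function $1_{\cO(u)}$ is a supersolution and $1-1_{\cO(-u)}$ is a subsolution of \eqref{ls}, with $F=F_{\rm free}$ if eventually $\gamma\le\eps$, and with $F=F_{\rm pin}$ under Assumption~\ref{a:pin}.
\end{lemma}

\begin{proof}
Consider first test functions with non-zero gradient. The supersolution inequality is then given by Lemmas~\ref{l:nonconvex} and~\ref{l:convex}. The function $-u$ has the force $-g<0$, so that the same lemmas give $V\ge H-g$ for all paraboloids which touch $\cO(-u)$. Reversing the orientation, we obtain the subsolution inequality for $F_{\rm free}$. Lemma~\ref{l:stop} adds $V\le0$ when all curvatures are negative, and this is the inequality for $F^*_{\rm pin}$.

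At vanishing gradient all operators involved have the envelopes of $|p|(H\pm g)$. For these it suffices to consider test functions $\varphi$ which also have $D^2\varphi=0$, see \cite{BG} and \cite[Chapter 2]{Giga}. Suppose that such a function tests $1_{\cO(\pm u)}$ from below at the origin and that $\p_t\varphi<0$. Then the origin is not in $\cO(\pm u)$. However, for every $A$ and small $\tau$, the closed ball of radius $A\sqrt\tau$ lies in $\cO(\pm u)$ at time $-\tau$. If $A^2>4d$, its evolution survives for longer than $\tau$. This contradicts Lemma~\ref{l:drop}.
\end{proof}

\section{Convergence}\label{s:conv}

\begin{theorem}\label{t:main}
Let $g>0$, $\eps\to0$ and $\delta/\eps\to0$. Let $\phi_0:\R^d\to[-1,1]$ be continuous and equal to a negative constant outside a ball, and let $u$ solve \eqref{ac} with $u(\cdot,0)=\phi_0$. Suppose that either
\begin{enumerate}
\item $\delta\le\eps|\log\eps|^{-\lambda}$ for some $\lambda>1$, and $F=F_{\rm free}$; or
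\item Assumption~\ref{a:pin} holds, and $F=F_{\rm pin}$.
\end{enumerate}
Let $\phi$ be the solution of \eqref{ls} with initial value $\phi_0$. Then $u\to\pm1$ locally uniformly in $\{\pm\phi>0,\ t>0\}$.
\end{theorem}

\begin{proof}
In the first case take $\alpha=1/\lambda$, so that $\gamma\le\eps$. In the second take $\alpha=\frac12$. Lemma~\ref{l:sub} then applies.

Let $\pm\phi_0(x_0)>0$. Lemma~\ref{l:gen}, followed by Lemma~\ref{l:drop} for a small ball, shows that $B_r(x_0)\times(0,r)\subset\cO(\pm u)$ for some $r>0$. Hence $1_{\cO(\pm u)}$ remains lower semi-continuous if it is given the initial value $1_{\{\pm\phi_0>0\}}$. By Lemmas~\ref{l:gen} and~\ref{l:half}, the complement of $\cO(-u)$ is bounded on bounded time intervals.

Equation \eqref{ls} is geometric, so that continuous non-decreasing functions of $\phi$ are again solutions \cite{Giga}. Theorem~\ref{t:comp} gives $\min\{\phi^\pm,1\}\le1_{\cO(\pm u)}$. Thus $\{\pm\phi>0,\ t>0\}\subset\cO(\pm u)$.
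\end{proof}

\section{Construction of pinned planes}\label{s:pin}

It remains to verify Assumption~\ref{a:pin}. The pinning force is exponentially small, and its first order expansion in the amplitude of $\theta$ need not be accurate. We use instead that it depends holomorphically on the amplitude.

Let $\theta_1\in C^\infty(\T^d)$ have mean zero and $|\theta_1|<1$. Suppose that the directions $k/|k|$ with $\hat\theta_1(k)\ne0$ are dense in the sphere. This holds, for instance, if no Fourier coefficient with $k\neq0$ vanishes.

\begin{theorem}\label{t:pin}
For almost every $\mu\in(0,1)$ the medium $\theta=1+\mu\theta_1$ has the following property. If
\[
n=\eps/\delta\in\mathbb N,\qquad n\to\infty,\qquad n\log n=o(|\log\eps|),
\]
then Assumption~\ref{a:pin} holds for every $g>0$. The limit in Theorem~\ref{t:main} is therefore the flow \eqref{pin}.
\end{theorem}

\begin{proof}
Fix $k$ with $\hat\theta_1(k)\ne0$ and let $e=k/|k|$. Constants may depend on $k$. We measure lengths in units of $\eps$, so that the medium has period $\eta=1/n$.

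{\em Step 1: Reduction.} For $\sigma\in\R$ put $s=x\cdot e-\sigma$ and $q=q(s)$. We consider functions which are periodic under $\eta(\Z^d\cap e^\perp)$, with norms weighted by $e^{|s|}$. Let $\langle\cdot\rangle$ be the integral over $s$ of the cross-sectional mean. The problem
\[
(-\Delta+W''(q))v=f+Sq',\qquad\langle vq'\rangle=0,
\]
has a unique solution $(v,S)$, and $\|v\|_{C^{1,1/2}}+|S|\le C\|f\|_{C^0}$. For the cross-sectional mean this is the usual statement for the ordinary differential operator, whose kernel is spanned by $q'$. On mean-free functions $(-\Delta+2)^{-1}$ has norm $O(\eta)$, since the cross-section has diameter $O(\eta)$, and a Neumann series applies. By first subtracting $(-\Delta+2)^{-1}f$ we see that also $\|v\|_{C^0}\le C\|J\|_{C^0}$ if $f=\dv J$.

The function $\theta_1(x/\eta)$ is the divergence of a periodic field of size $O(\eta)$. For $f=\theta_1(x/\eta)N$ we thus have $\|v\|_{C^0}\le C\eta\|N\|_{C^1}$, and by interpolation $\|v\|_{C^1}\le C\eta^{1/3}\|N\|_{C^1}$. We apply the contraction principle with
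\[
f=-3qv^2-v^3-\mu\theta_1(x/\eta)W'(q+v).
\]
For large $n$ and complex $|\mu|\le6$, it gives $w=q+v$ and $S=S(\mu,\sigma)$ such that
\[
-\Delta w+\theta(x/\eta)W'(w)=Sq',\qquad\|v\|_{C^1}+|S|=o(1).
\]
The solution is holomorphic in $\mu$, real for real $\mu$, and smooth in $\sigma$. By uniqueness, $S$ has the period $\eta|k|$ in $\sigma$.

{\em Step 2: The size of $S$.} Let $\hat S(\mu)$ be the mean of $S(\mu,\sigma)e^{-2\pi in|k|\sigma}$ over a period. Then $\hat S(0)=0$ and
\[
c_0\hat S'(0)=\hat\theta_1(k)\int_\R e^{2\pi in|k|s}\,(W(q))'\,ds .
\]
Since $W(q)=\frac14\operatorname{sech}^4(s/\sqrt2)$ and
\[
\int_\R e^{i\xi t}\operatorname{sech}^4t\,dt=\frac{\pi\xi(\xi^2+4)}{6\sinh(\pi\xi/2)},
\]
we have $|\hat S'(0)|\ge e^{-Cn}$.

We now use Cartan's estimate \cite[Lecture 11]{Lev}. If $f$ is holomorphic on $|\mu|\le6$ with $f(0)=1$, and $0<r<\frac12$, then $\log|f|\ge-C\log(1/r)\log\sup|f|$ on the unit disc, outside discs whose radii sum to at most $r$. We take $f=\hat S(\mu)/(\mu\hat S'(0))$ and $r=n^{-2}$. By the Borel--Cantelli lemma, almost every $\mu\in(0,1)$ satisfies
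\[
|\hat S(\mu)|\ge\mu\,e^{-Cn\log n}\quad\text{for all large }n .
\]
There are countably many $k$, so that one null set serves for all. Under our hypothesis on $n$ it follows that $|\hat S(\mu)|/\eps\to\infty$.

{\em Step 3: The sign of $S$.} The energy $\langle\frac12|\nabla w|^2+\theta W(w)\rangle$ is periodic in $\sigma$. Its derivative is
\[
S\langle q'\p_\sigma w\rangle=S\bigl(-c_0+\langle q''v\rangle\bigr)=-(c_0+o(1))S,
\]
where we differentiated the constraint $\langle vq'\rangle=0$. Over a period we therefore have $\int S^-\le2\int S^+$. Hence $S\ge\frac13|\hat S(\mu)|\gg\eps$ for some $\sigma\in[0,\eta|k|]$.

{\em Step 4: The barrier.} For this $\sigma$ and a small fixed $\beta$, put $\bar u=w+\beta S$. Then
\[
-\Delta\bar u+\theta W'(\bar u)=S\bigl(q'+\beta\theta W''(q)+o(1)\bigr)\ge cS\ge\eps g\,\omega(\bar u),
\]
so that $\bar u$ is a supersolution. The minimum principle gives $w\ge-1$, and hence $\bar u\ge-1+\eps^2$. Finally $|w\mp1|\le Ce^{-|s|}$ for $\pm s>0$. In the original variables this gives the two remaining bounds of Assumption~\ref{a:pin}.
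\end{proof}

For any $0<\lambda<1$, the choice $n=\lceil|\log\eps|^\lambda\rceil$ satisfies the hypothesis of Theorem~\ref{t:pin} together with $\delta\le\eps|\log\eps|^{-\lambda}$. The exponent $1$ in Theorem~\ref{t:main} therefore cannot be lowered. We have not determined the limit in the window between the two regimes, where we expect that only finitely many directions are pinned.

\begin{thebibliography}{99}
\bibitem{ABC} N. Ansini, A. Braides, V. Chiad\`o Piat. Gradient theory of phase transitions in composite media. {\em Proc. Roy. Soc. Edinburgh Sect. A} 133 (2003).
\bibitem{BG} G. Barles, C. Georgelin. A simple proof of convergence for an approximation scheme for computing motions by mean curvature. {\em SIAM J. Numer. Anal.} 32 (1995).
\bibitem{BSS} G. Barles, H. M. Soner, P. E. Souganidis. Front propagation and phase field theory. {\em SIAM J. Control Optim.} 31 (1993).
\bibitem{BS} G. Barles, P. E. Souganidis. A new approach to front propagation problems: theory and applications. {\em Arch. Ration. Mech. Anal.} 141 (1998).
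\bibitem{Caf} L. A. Caffarelli. A Harnack inequality approach to the regularity of free boundaries I. {\em Rev. Mat. Iberoam.} 3 (1987).
\bibitem{Cahn} J. W. Cahn. Theory of crystal growth and interface motion in crystalline materials. {\em Acta Metall.} 8 (1960).
\bibitem{CMV} J. W. Cahn, J. Mallet-Paret, E. S. Van Vleck. Traveling wave solutions for systems of ODEs on a two-dimensional spatial lattice. {\em SIAM J. Appl. Math.} 59 (1999).
\bibitem{CIL} M. G. Crandall, H. Ishii, P.-L. Lions. User's guide to viscosity solutions of second order partial differential equations. {\em Bull. Amer. Math. Soc.} 27 (1992).
\bibitem{CFG} R. Cristoferi, I. Fonseca, L. Ganedi. Homogenization and phase separation with fixed wells -- the supercritical case. Preprint, 2023.
\bibitem{CGP} R. Cristoferi, L. Ganedi, L. Pignatelli. Sharp interface limit of the Allen--Cahn equation with small periodic heterogeneities. arXiv:2612.26630.
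\bibitem{DY} N. Dirr, N. K. Yip. Pinning and de-pinning phenomena in front propagation in heterogeneous media. {\em Interfaces Free Bound.} 8 (2006).
\bibitem{FM} W. M. Feldman, P. S. Morfe. The occurrence of surface tension gradient discontinuities and zero mobility for Allen--Cahn and curvature flows in periodic media. {\em Interfaces Free Bound.} 25 (2023).
\bibitem{FLS} J. Fischer, T. Laux, T. M. Simon. Convergence rates of the Allen--Cahn equation to mean curvature flow: a short proof based on relative entropies. {\em SIAM J. Math. Anal.} 52 (2020).
\bibitem{Giga} Y. Giga. {\em Surface Evolution Equations: A Level Set Approach.} Birkh\"auser, 2006.
\bibitem{GSS} M. E. Gurtin, H. M. Soner, P. E. Souganidis. Anisotropic motion of an interface relaxed by the formation of infinitesimal wrinkles. {\em J. Differential Equations} 119 (1995).
\bibitem{Hag} A. Hagerty. A note on homogenization effects on phase transition problems. arXiv:1811.07357.
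\bibitem{Lev} B. Ya. Levin. {\em Lectures on Entire Functions.} American Mathematical Society, 1996.
\bibitem{Mor1} P. S. Morfe. A variational principle for pulsating standing waves and an Einstein relation in the sharp interface limit. arXiv:2003.07298.
\bibitem{Mor2} P. S. Morfe. Homogenization of the Allen--Cahn equation with periodic mobility. arXiv:2011.15012.
\bibitem{MW} P. S. Morfe, C. Wagner. Diffuse interface energies with microscopic heterogeneities I: homogenization. arXiv:2408.14914.
\bibitem{Mos} J. Moser. A stability theorem for minimal foliations on a torus. {\em Ergodic Theory Dynam. Systems} 8$^*$ (1988).
\end{thebibliography}

\end{document}
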